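\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\title{A Szeg\H{o}--Widom limit theorem for matrix weights in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics, including the constant term, of block moment determinants for planar weights $g(z)e^{-nQ(z)}$, where $g$ is matrix valued and need not be Hermitian. The droplet of $Q$ has a regular boundary and arbitrary topology. When it is connected, the constant is the exponential of the level one Wess--Zumino--Witten action of $g$, extended to the Riemann sphere by a Wiener--Hopf factorization. For positive weights this extension is given by the matrix Szeg\H{o} function. We deduce that smooth non-commuting linear statistics of quantum Hall droplets have explicit non-Gaussian limit laws, and we obtain outer asymptotics of planar matrix orthogonal polynomials. The main tool is a splitting of Hankel operators into an edge part and a bulk part.
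\end{abstract}
\textbf{MSC classification numbers:} 47B35, 60B20, 42C05, 81V70

\section{Introduction}

The subject of this paper is the block moment determinant
\begin{equation}\label{eq:Zn}
Z_n(g)=\det\left[\int_\C \bar z^{\,j}z^k\,g(z)\,e^{-nQ(z)}\,dA(z)\right]_{j,k=0}^{n-1},
\qquad dA=\frac{dx\,dy}{\pi},
\end{equation}
where $Q$ is a real potential and $g$ is an $r\times r$ matrix function that does not depend on $n$.

Let $P_n$ be the orthogonal projection of $L^2(\C,dA)$ onto the weighted polynomials $pe^{-nQ/2}$ with $\deg p<n$, and let $K_n(z,w)$ be its kernel. We let $P_n$ act componentwise on $\C^r$-valued functions. If $\Psi_n$ is the normalized wedge product of an orthonormal basis of its range, then
\begin{equation}\label{eq:slater}
\frac{Z_n(g)}{Z_n(I_r)}=\det\left(P_ngP_n+1-P_n\right)=\left\langle g^{\otimes nr}\Psi_n,\Psi_n\right\rangle .
\end{equation}
For $r=1$ and $g=e^f$ this is the Laplace transform of the linear statistic $\sum_jf(z_j)$ of a random normal matrix. For $r\geq2$, the state $\Psi_n$ is an integer quantum Hall droplet with $r$ internal states, and \eqref{eq:slater} is the expectation of a non-abelian gauge transformation.

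On the unit circle, the passage from scalar to matrix symbols in the strong Szeg\H{o} theorem is due to Widom \cite{Widom}. In the plane, the scalar theorem is the central limit theorem of Rider and Vir\'ag \cite{RV} for $Q=|z|^2$, and of Ameur, Hedenmalm and Makarov \cite{AHM11,AHM15} for general $Q$ with a connected droplet. See \cite{BBNY,LS} for other temperatures. Disconnected droplets are treated in \cite{ACC} for radial potentials, and in \cite{AC} for one ring-shaped gap satisfying compatibility conditions. All these results concern $r=1$.

For $r\geq2$, formal semiclassical computations by Karabali and Nair \cite{KN} and by Polychronakos \cite{Poly} predict that such droplets are governed by a Wess--Zumino--Witten (WZW) action \cite{Witten}. On a closed Riemann surface with a completely filled Landau level, and for positive $g$, results of this kind can be extracted from the theory of analytic torsion \cite{BGS,BV}. That setting has no edge. To our knowledge, the planar counterpart of Widom's theorem has been open, even for $Q=|z|^2$.

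We prove this counterpart under the following hypotheses. Write $\Delta=\partial\dbar$, and let $\check Q$ be the largest subharmonic minorant of $Q$ that is at most $\log|z|^2+O(1)$ at infinity. The droplet is $S=\{Q=\check Q\}$.

\begin{assumption}\label{ass}
Throughout the paper we suppose the following.
\begin{itemize}
\item $Q$ is smooth on $\C$, and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.
\item In a neighborhood of $S$, the potential $Q$ is real analytic and $\Delta Q>0$.
\item $S$ is the closure of its interior, and $\Gamma=\partial S$ consists of finitely many disjoint real analytic Jordan curves.
\end{itemize}
\end{assumption}

The droplet may have any number of components and holes. We put $\Omega=\widehat\C\setminus S$ and orient $\Gamma$ as the boundary of $\Omega$. Recall that $\check Q$ is of class $C^1$, is harmonic in $\C\setminus S$, and equals $\log|z|^2+O(1)$ at infinity. The equilibrium measure is $1_S\Delta Q\,dA$.

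Our proof uses the operator theoretic approach to Szeg\H{o} theorems of \cite{BH,Ehr,Widom}. The new difficulty is that the Hankel operators $(1-P_n)\phi P_n$ do not converge in Hilbert--Schmidt norm. Part of their mass stays at the edge, and the rest is spread over many small singular values in the bulk. We compute both parts and show, by an exact count, that together they exhaust the total mass. As in the work of Breuer and Duits on the real line \cite{BD}, it suffices to study multiplication by $z$.

\section{Toeplitz operators on the boundary}

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. The trace of an operator is $\Tr$ and that of an $r\times r$ matrix is $\tr$.

Let $P$ be an orthogonal projection on a scalar $L^2$ space, acting componentwise on vectors. For a bounded matrix function $\phi$ put
\[
T(\phi)=P\phi P,\qquad H(\phi)=(1-P)\phi P,\qquad C(\phi)=\phi P-P\phi .
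\]
Then $H(\phi)=C(\phi)P=(1-P)C(\phi)$, and
\begin{equation}\label{eq:alg}
C(\phi)=H(\phi)-H(\phi^*)^*,\qquad T(\phi\psi)-T(\phi)T(\psi)=H(\phi^*)^*H(\psi).
\end{equation}

By a \emph{path} on a compact set $X$ we mean a $C^1$ map $s\mapsto g_s$ from $[0,1]$ to the invertible $C^1$ matrix functions on $X$, with $g_0=I_r$. We always write $a_s=g_s^{-1}\dot g_s$. Let $U_s$ solve $\dot U_s=U_sT(a_s)$ with $U_0=1$. Differentiating $(T(g_s)+1-P)U_s^{-1}$ and using \eqref{eq:alg}, we get
\begin{equation}\label{eq:F}
F:=\bigl(T(g_1)+1-P\bigr)U_1^{-1}=1+\int_0^1H(g_s^*)^*H(a_s)\,U_s^{-1}\,ds .
\end{equation}
These operators carry a subscript $n$ when $P=P_n$. Without a subscript they refer to a projection $\Pi$ on the boundary, which we now define.

Let $\gamma_1,\dots,\gamma_m$ be closed curves in $\C\setminus S$ that form a basis of $H_1(\Omega,\mathbb Z)$. Thus $S$ has $m+1$ components. Fix real harmonic functions $h=(h_1,\dots,h_m)$ in a neighborhood of $\overline\Omega$, including infinity, with $\oint_{\gamma_i}*dh_j=4\pi\delta_{ij}$. Define
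\[
\tau_j=\frac1{4\pi}\oint_{\gamma_j}*d\check Q,\qquad
w_\theta=\frac{e^{-\theta\cdot h}}{\sqrt{2\Delta Q}}\quad\text{on }\Gamma,\qquad\theta\in\mathbb R^m .
\]
The number $\tau_j$ is the equilibrium mass enclosed by $\gamma_j$, counted with winding numbers.

For $k=0,1,2$, let $\cO_k$ be the space of functions that are holomorphic in a neighborhood of $\overline\Omega$ and are $O(z^{-k})$ at infinity. Let $\Pi^{(k)}$ be the orthogonal projection of $\mathcal K_\theta=L^2(\Gamma,w_\theta|dz|)$ onto the closure of $\cO_k$, and put $\Pi=\Pi^{(1)}$. Finally, let $\nu$ be the unit normal to $\Gamma$ pointing into $\Omega$, viewed as a complex number.

\begin{proposition}\label{prop:boundary}
\begin{enumerate}
\item[(i)] For $k=1,2$, the functions $\overline{q\nu}/w_\theta$ with $q\in\cO_{2-k}$ form a dense subspace of $\ker\Pi^{(k)}$.
\item[(ii)] For scalar $\phi,\psi\in C^1(\Gamma)$, the operator $C(\phi)$ is Hilbert--Schmidt and
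\begin{equation}\label{eq:HH}
\Tr\bigl(H(\bar\phi)^*H(\psi)-H(\bar\psi)^*H(\phi)\bigr)=\frac1{2\pi i}\oint_\Gamma\psi\,d\phi .
\end{equation}
\item[(iii)] For a path on $\Gamma$, the Fredholm determinant
\begin{equation}\label{eq:E}
E(\theta)=\det F
\end{equation}
is a continuous $\mathbb Z^m$-periodic function of $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal Cu$ be the boundary value, from $\Omega$, of the Cauchy integral of $u$ over $\Gamma$. This is a bounded projection onto the closure of $\cO_1$.

(i) The function $\overline{u\nu}/w_\theta$ is orthogonal to $\cO_1$ if and only if $\oint fu\,dz=0$ for all $f\in\cO_1$. This holds for $u\in\cO_1$ by Cauchy's theorem. Conversely, taking $f=1/(z-a)$ shows that the Cauchy integral of $u$ vanishes inside $S$, so $u=\mathcal Cu$. This proves the case $k=1$. The case $k=2$ follows because $\cO_2=\{f\in\cO_1:\oint f\,dz=0\}$.

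(ii) Let $\Pi_0$ be the direct sum of the Riesz projections of the components of $\Gamma$, parametrized by arc length. The operators $\mathcal C-\Pi_0$ and $[\Pi_0,w_\theta]$ have smooth kernels. Hence so does $\mathcal C-\mathcal C^*$, where the adjoint is taken in $\mathcal K_\theta$. From $\Pi\mathcal C=\mathcal C$ and $\Pi\mathcal C^*=\Pi$ we get the formula of Kerzman and Stein \cite{KS},
\[
\Pi=\mathcal C\,(1+\mathcal C-\mathcal C^*)^{-1}.
\]
Therefore $\Pi-\Pi_0$ is of trace class, and it depends continuously on $\theta$ in trace norm. In particular $C(\phi)$ is Hilbert--Schmidt. The left side of \eqref{eq:HH} equals $\Tr[T(\psi),T(\phi)]$, and this does not change when $\Pi$ is replaced by $\Pi_0$. On each circle it then equals $\sum_kk\hat\phi_k\hat\psi_{-k}$, which is the Helton--Howe formula \cite{HH}.

(iii) Continuity follows from \eqref{eq:F} and the continuity just proved. Next, $e^{h_j}=|f_j|^2$ for a zero-free $f_j\in\cO_0$. Multiplication by $f_j$ is a unitary map from $\mathcal K_\theta$ to $\mathcal K_{\theta+e_j}$ that preserves $\cO_1$. This gives periodicity.
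\end{proof}

\section{Matrix Szeg\H{o} function and WZW action}

Suppose that $S$ is connected. Then $m=0$ and every component of $\Omega$ is a Jordan domain. A \emph{canonical factorization} of a smooth invertible matrix function $g$ on $\Gamma$ is an identity $g=g_-g_+$, where $g_+$ and $g_-^*$ are holomorphic in $\Omega$, and smooth and invertible on $\overline\Omega$.

\begin{proposition}\label{prop:fact}
Let $S$ be connected. The operator $T(g)$ is invertible on the range of $\Pi$ if and only if $g$ has a canonical factorization. If $g=M$ is Hermitian positive definite, there is one of the form $M=D^*D$.
\end{proposition}

\begin{proof}
Let $\varphi$ map the unit disc conformally onto a component of $\Omega$, with $\varphi(0)=\infty$ for the unbounded component. Let $\omega$ be the scalar outer function with $|\omega|^2=(w_\theta\circ\varphi)|\varphi'|$. Consider the map $f\mapsto\omega\cdot(f\circ\varphi)$, divided by the disc variable for the unbounded component. These maps make $T(g)$ unitarily equivalent to the direct sum of the classical block Toeplitz operators with symbols $g\circ\varphi$. For those, the assertions are the theorems of Gohberg and Krein and of Wiener and Masani, see \cite{CG,WM}.
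\end{proof}

We call $D$ the matrix Szeg\H{o} function of $M$. The factors $g_\pm$ are unique up to constant matrices that cancel in their product. So if $g$ is given on $S$ and has a canonical factorization on $\Gamma$, it has a well defined extension to the sphere,
\begin{equation}\label{eq:gS}
g^S=g\quad\text{on }S,\qquad g^S=g_-g_+\quad\text{on }\Omega .
\end{equation}
For $r=1$, this amounts to extending $\log g$ harmonically.

Given a path on $X$, we put
\begin{equation}\label{eq:I}
\mathcal I_X=\int_0^1\!\!\int_X\tr\bigl(g_s^{-1}\partial g_s\;\dbar a_s\bigr)\,dA\,ds .
\end{equation}
The WZW action of a Lipschitz map $g:\widehat\C\to GL_r(\C)$ is
\begin{equation}\label{eq:WZW}
\mathcal W(g)=\frac12\int_\C\tr\bigl(g^{-1}\partial g\;g^{-1}\dbar g\bigr)\,dA
+\frac1{12\pi i}\int_{[0,1]\times\widehat\C}\tr\bigl(\tilde g^{-1}d\tilde g\bigr)^{3},
\end{equation}
where $\tilde g$ is a Lipschitz homotopy from $I_r$ to $g$. Such a homotopy exists because $\pi_2(GL_r(\C))=0$. Changing it changes $\mathcal W$ by an element of $2\pi i\mathbb Z$, see \cite{Witten}. Hence $e^{\mathcal W(g)}$ is well defined.

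\begin{proposition}\label{prop:action}
\begin{enumerate}
\item[(i)] Let $g_s$ be continuous on $\widehat\C$, and suppose that its restrictions to $S$ and $\overline\Omega$ are smooth paths. Then $\mathcal I_S+\mathcal I_\Omega=\mathcal W(g_1)$.
\item[(ii)] Let $\Phi$ be a Hermitian $C^1$ matrix function with eigenvalues $\lambda_i(z)$, and let $\xi\in\C$. For the path $g_s=e^{s\xi\Phi}$,
\begin{equation}\label{eq:don}
\mathcal I_X=\xi^2\int_X\sum_{i,j}\rho\bigl(\xi(\lambda_i-\lambda_j)\bigr)\,|(\dbar\Phi)_{ij}|^2\,dA,
\qquad\rho(x)=\frac{e^x-1-x}{x^2}.
\end{equation}
The entries of $\dbar\Phi(z)$ are taken in an orthonormal eigenbasis of $\Phi(z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $\alpha=g_s^{-1}dg_s=\alpha_1\,dz+\alpha_2\,d\bar z$. From $\dot\alpha=da+[\alpha,a]$ we get
\[
2\tr(\alpha_1\dbar a)=\partial_s\tr(\alpha_1\alpha_2)+\tr(\alpha_1\dbar a-\alpha_2\partial a).
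\]
The first term gives the first term of \eqref{eq:WZW}. For the second, use $dz\wedge d\bar z=-2\pi i\,dA$ and
\[
\tr(\alpha\wedge da)=-d\tr(a\alpha)-\tr(a\,\alpha\wedge\alpha).
\]
The boundary terms from $S$ and $\Omega$ cancel, and $\tr(\tilde g^{-1}d\tilde g)^3=3\,ds\wedge\tr(a\,\alpha\wedge\alpha)$.

(ii) Insert $a_s=\xi\Phi$ and $g_s^{-1}\partial g_s=\xi\int_0^se^{-y\xi\Phi}(\partial\Phi)e^{y\xi\Phi}\,dy$ in \eqref{eq:I}, and use $\partial\Phi=(\dbar\Phi)^*$.
\end{proof}

For $\xi=1$, the expression \eqref{eq:don} is Donaldson's functional \cite{Don} of the metric $e^\Phi$ on the trivial bundle.

\section{Main results}

We say that $g$ is \emph{admissible} if it is measurable, has at most polynomial growth, is of class $C^1$ near $S$, and $\det g$ has a continuous logarithm on $S$. The set $S$ has the homotopy type of a graph, and $\det$ induces an isomorphism on $\pi_1(GL_r(\C))$. So the last condition says exactly that there is a path on $S$ with $g_1=g$.

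Such a path selects the logarithm $\ell=\int_0^1\tr a_s\,ds$ of $\det g$. We continue $\ell$ as a logarithm of $\det g$ to a neighborhood of $S$, and then in any bounded measurable way to $\C$. We put
\[
m_n(\ell)=\int_\C\ell(z)K_n(z,z)\,dA(z).
\]
This is the mean of a scalar linear statistic. It vanishes when $\det g=1$ and the path is taken in $SL_r(\C)$. For connected $S$ and smooth $\ell$, it equals $n\int_S\ell\,\Delta Q\,dA$ plus an explicit constant plus $o(1)$, see \cite{AHM15}.

Our first result holds for droplets of any topology.

\begin{theorem}\label{th:general}
Let $g$ be admissible, and fix a path on $S$ with $g_1=g$. Then, as $n\to\infty$,
\begin{equation}\label{eq:main}
\frac{Z_n(g)}{Z_n(I_r)}=e^{m_n(\ell)}\left(e^{\mathcal I_S}E(n\tau)+o(1)\right),
\end{equation}
where $\mathcal I_S$ is given by \eqref{eq:I}, and $E$ is the determinant \eqref{eq:E} for the restriction of the path to $\Gamma$.
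\end{theorem}

\begin{remark}
As in Widom's theorem, the constant involves an operator determinant, and no invertibility of a Toeplitz operator is assumed. If $S$ is disconnected, $E(n\tau)$ is quasi-periodic in $n$. No radial symmetry or compatibility condition is needed.
\end{remark}

For a connected droplet, the two factors in \eqref{eq:main} combine into a closed formula.

\begin{theorem}\label{th:WZW}
Let $S$ be connected, and let $g$ be admissible and smooth near $S$. If $g$ has a canonical factorization on $\Gamma$, then
\begin{equation}\label{eq:mainWZW}
\lim_{n\to\infty}e^{-m_n(\ell)}\frac{Z_n(g)}{Z_n(I_r)}=e^{\mathcal W(g^S)} .
\end{equation}
Otherwise the limit is zero.

In particular, let $g=M$ be positive definite, and define $\Phi=\log M$ on $S$ and $\Phi=\log(D^*D)$ on $\Omega$. Then, in the notation of \eqref{eq:don},
\begin{equation}\label{eq:mainpos}
\log\frac{Z_n(M)}{Z_n(I_r)}=m_n(\ell)+\int_\C\sum_{i,j}\rho(\lambda_i-\lambda_j)\,|(\dbar\Phi)_{ij}|^2\,dA+o(1),
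\end{equation}
where $\ell$ is the real logarithm of $\det M$ near $S$.
\end{theorem}

Thus the constant depends on $Q$ only through the droplet. For $r=1$, the integral in \eqref{eq:mainpos} is $\frac12\int|\dbar\Phi|^2dA$, which is half of the limiting variance in \cite{AHM15,RV}.

\begin{example}
Let $Q=|z|^2$, so that $S$ is the unit disc, and let $b\in\mathbb R$. The following weight has the indicated Szeg\H{o} function:
\[
M=\begin{pmatrix}1+b^2|z|^2&b\bar z\\ bz&1\end{pmatrix},\qquad
D=\frac1{\sqrt{1+b^2}}\begin{pmatrix}1+b^2&b/z\\0&1\end{pmatrix}.
\]
Use $b$ as the path parameter in \eqref{eq:I}. The inner integral equals $b$ over $S$ and $b(1-b^2)/(1+b^2)$ over $\Omega$. Their sum is the derivative of $\log(1+b^2)$, so the limit \eqref{eq:mainWZW} is $1+b^2$. In this case a Schur complement confirms the result for every $n$, since $Z_n(M)/Z_n(I_2)=\det(1+b^2H_n(z)^*H_n(z))=1+b^2$.
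\end{example}

A bounded Hermitian matrix function $\Phi$ defines the observable $X_n=\sum_{j=1}^{nr}\Phi(z_j)$, where the $j$th term acts on the internal state of the $j$th particle. Its law in the state $\Psi_n$ has Laplace transform $Z_n(e^{\xi\Phi})/Z_n(I_r)$ and mean $m_n(\tr\Phi)$. For connected $S$ and smooth $\Phi$, Theorem \ref{th:WZW} therefore gives the limit law of the centered observable. This law is especially simple when the edge does not contribute.

\begin{corollary}\label{cor:law}
Let $S$ be arbitrary, and let $\Phi$ be bounded, Hermitian, $C^1$ near $S$, and constant on $\Gamma$. Then $X_n-m_n(\tr\Phi)$ converges, in law and with all moments, to the centered infinitely divisible law with cumulants
\[
\kappa_k=\int_S\sum_{i,j}(\lambda_i-\lambda_j)^{k-2}\,|(\dbar\Phi)_{ij}|^2\,dA,\qquad k\geq2 .
\]
This law is Gaussian if and only if $[\Phi,\dbar\Phi]=0$ on $S$.
\end{corollary}

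\begin{proof}
For the path $e^{s\xi\Phi}$ we have $H(a_s)=0$, so $E=1$. By Theorem \ref{th:general}, the Laplace transforms converge for all real $\xi$ to the exponential of \eqref{eq:don} with $X=S$. That expression is Kolmogorov's canonical form of an infinitely divisible law, and its Taylor coefficients give $\kappa_k$. Finally, $\kappa_4=\int_S\|[\Phi,\dbar\Phi]\|_2^2\,dA$, and if this vanishes then so do all $\kappa_k$ with $k\geq3$.
\end{proof}

For instance, if $\Phi$ is a field of orthogonal projections, the limit is the centered difference of two independent Poisson variables, with means $\int_S\|\Phi\,\dbar\Phi\|_2^2\,dA$ and $\int_S\|(\dbar\Phi)\Phi\|_2^2\,dA$.

Our last result concerns orthogonal polynomials. Given a positive weight $M$, let $p_n^M$ be the monic matrix polynomial of degree $n-1$ with $\int\bar z^{\,j}Mp_n^Me^{-nQ}dA=0$ for $0\leq j<n-1$. Put $\mathcal H_n^M=\int(p_n^M)^*Mp_n^Me^{-nQ}dA$. Let $p_n$ and $\mathcal H_n$ be the scalar quantities for the weight $e^{-nQ}$.

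\begin{theorem}\label{th:OP}
Let $S$ be connected. Let $M$ be positive definite and smooth near $S$, with $M$ and $M^{-1}$ bounded. Then
\[
\frac{\mathcal H_n^M}{\mathcal H_n}\to D(\infty)^*D(\infty),\qquad
\frac{p_n^M(z)}{p_n(z)}\to D(z)^{-1}D(\infty),
\]
the latter locally uniformly in the unbounded component of $\C\setminus S$.
\end{theorem}

The scalar polynomials $p_n$ are studied by Hedenmalm and Wennman \cite{HW}. For analogues of Theorem \ref{th:OP} on an interval, see \cite{AN,DKR}.

\section{Asymptotic analysis of the projections}

\subsection{Known estimates}

We use three standard facts. The first is the bound \cite{AHM10}
\begin{equation}\label{eq:K1}
K_n(z,z)\leq Cn\,e^{-n(Q-\check Q)(z)},\qquad z\in\C .
\end{equation}
It implies $|K_n(z,w)|\leq Cn$. The second is the bulk scaling limit \cite{AHM11,Ber}: for $z$ in the interior of $S$ and $u\in\C$,
\begin{equation}\label{eq:K2}
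n^{-1}\bigl|K_n(z,z+u/\sqrt n)\bigr|\to\Delta Q(z)\,e^{-\Delta Q(z)|u|^2/2}.
\end{equation}
The third is H\"ormander's estimate \cite[Theorem 4.4.2]{Hor} for the subharmonic weight $(n-2)\check Q$. Since $e^{-2\check Q}$ is comparable to $(1+|z|^2)^{-2}$, it says that for smooth $f$ supported in $S$ there is a solution of $\dbar v=f$ with
\begin{equation}\label{eq:K3}
\int|v|^2e^{-nQ}dA\leq\int|v|^2e^{-n\check Q}dA\leq C\int|f|^2e^{-nQ}dA .
\end{equation}
This $v$ is holomorphic outside $S$, and finiteness of the middle integral forces $v=O(z^{n-2})$ at infinity.

The harmonic function $\check Q|_{\C\setminus S}$ has real analytic boundary values, so it continues across $\Gamma$ to a harmonic function $V$. On $\Gamma$, the function $Q-V$ vanishes together with its gradient, and its second normal derivative is $4\Delta Q>0$. Hence, near $\Gamma$,
\[
Q-V=t^2,
\]
where $t$ is real analytic, $t>0$ in $\Omega$, and $|\nabla t|=\sqrt{2\Delta Q}$ on $\Gamma$. Outside any neighborhood of $S$ we have $Q-\check Q\geq c\log(2+|z|)$ for some $c>0$.

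\begin{lemma}\label{lem:out}
Let $u$ have at most polynomial growth, be $C^1$ near $S$, and vanish on $S$. Then $\int|u|K_n(z,z)\,dA\to0$. Consequently $\|T_n(u)\|_1\to0$ and $\|uP_n\|_2\to0$.
\end{lemma}

\begin{proof}
The gradient of $u$ vanishes on $\Gamma$, so $u=o(t)$ there. Now use \eqref{eq:K1} and $\int_0^\infty nte^{-nt^2}dt=\frac12$. The last two assertions follow by applying the first one to $u$ and to $|u|^2$.
\end{proof}

In particular, next to $P_n$ we may replace the function $z$ by a compactly supported smooth function that equals $z$ on a large disc. We do so without further comment.

\subsection{First step. The edge}

Let $\theta_n\in[0,1)^m$ be the fractional part of $n\tau$. \emph{In the rest of this section we work along a subsequence for which $\theta_n\to\theta$}, and $\Pi$ acts in $\mathcal K_\theta$.

Fix a thin tubular neighborhood $\mathcal N=\{|t|<\delta\}$ of $\Gamma$. All conjugate periods of $nV-\theta_n\cdot h$ lie in $4\pi\mathbb Z$. So this function equals $\log|G_n|^2$, where $G_n$ is holomorphic and zero-free in $(\Omega\cup\mathcal N)\setminus\{\infty\}$ and has a pole of order $n$ at infinity. Thus
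\begin{equation}\label{eq:Gn}
|G_n|^2e^{-nQ}=e^{-n(Q-V)}e^{-\theta_n\cdot h}.
\end{equation}
Put $\varepsilon_n=(\pi n)^{1/4}G_ne^{-nQ/2}1_{\mathcal N}$.

We use coordinates $(\zeta,t)$ in $\mathcal N$, where $\zeta$ is the nearest point of $\Gamma$. Then $dA=j(\zeta,t)\,|d\zeta|\,dt$ with $j(\zeta,0)=1/(\pi|\nabla t|)$. By \eqref{eq:Gn},
\[
\beta_n(\zeta)^2:=\frac1{w_\theta(\zeta)}\int_{-\delta}^{\delta}|\varepsilon_n|^2j\,dt\to1
\]
uniformly on $\Gamma$. The formula $J_nf=f(\zeta)\,\varepsilon_n/\beta_n(\zeta)$ defines an isometry $J_n:\mathcal K_\theta\to L^2(\C,dA)$. On each normal segment, the measure $|\varepsilon_n|^2j\,dt$ concentrates at $t=0$, uniformly in $\zeta$. Hence, if $\phi$ is bounded on $\mathcal N$ and continuous near $\Gamma$,
\begin{equation}\label{eq:mult}
\|\phi J_n-J_n\phi\|\to0,\qquad\|\phi\,\varepsilon_n-J_n(\phi|_\Gamma)\|_{L^2}\to0 .
\end{equation}

For $k=1,2$, let $P_n^{(k)}$ be the projection onto the functions $pe^{-nQ/2}$ with $\deg p\leq n-k$. Thus $P_n^{(1)}=P_n$. The next proof uses two devices from \cite{HW} in a simple form: a $\dbar$-correction of a function holomorphic in $\Omega$, and Cauchy's theorem along a family of curves.

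\begin{proposition}\label{prop:edge}
For $k=1,2$, we have $P_n^{(k)}J_n-J_n\Pi^{(k)}\to0$ strongly.
\end{proposition}

\begin{proof}
It is enough to test on dense subspaces of the range and of the kernel of $\Pi^{(k)}$.

Let $f\in\cO_k$, and choose $\delta'<\delta$ so that $f$ is holomorphic near $\{|t|\leq\delta'\}$. Let $\chi$ be smooth, equal to $1$ on $\Omega\cup\{|t|\leq\delta'/2\}$, and supported in $\Omega\cup\{|t|<\delta'\}$. Put $f_n=(\pi n)^{1/4}\chi fG_n$. By \eqref{eq:Gn} and \eqref{eq:mult}, we have $f_ne^{-nQ/2}-J_nf\to0$ in $L^2$. The function $\dbar f_n$ is supported in $S$, and
\[
|\dbar f_n|^2e^{-nQ}\leq C\sqrt n\,e^{-n\delta'^2/4}.
\]
Let $v_n$ be the solution of $\dbar v_n=\dbar f_n$ given by \eqref{eq:K3}. Then $v_ne^{-nQ/2}\to0$ in $L^2$. Moreover $f_n-v_n$ is entire and $O(z^{n-k})$, so it is a polynomial of degree at most $n-k$. Therefore $P_n^{(k)}J_nf-J_nf\to0$.

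Now let $q\in\cO_{2-k}$, choose $\delta'$ for $q$ in the same way, and let $\deg p\leq n-k$. The function $pq/G_n$ is $O(z^{-2})$ at infinity, so its contour integral over every level set $\{t=c\}$ with $|c|<\delta'$ vanishes. The unit normal to this level set is $2\dbar t/|\nabla t|$. We integrate against $e^{-nc^2}dc$ and use the coarea formula:
\begin{equation}\label{eq:coarea}
\int_{|t|<\delta'}\frac{pq}{G_n}\,\dbar t\;e^{-nt^2}dA=0 .
\end{equation}
By \eqref{eq:Gn}, this says that $pe^{-nQ/2}$ is orthogonal to $\phi_n\varepsilon_n$, where
\[
\phi_n=\overline{q\,\dbar t}\;e^{\theta_n\cdot h}\,1_{\{|t|<\delta'\}} .
\]
The functions $\phi_n$ converge uniformly, and their limit equals $\overline{q\nu}/(2w_\theta)$ on $\Gamma$. By \eqref{eq:mult}, $P_n^{(k)}J_n(\overline{q\nu}/w_\theta)\to0$. Proposition \ref{prop:boundary}(i) completes the proof.
\end{proof}

We write $A_n\simeq A_n'$ if $\|A_n-A_n'\|_2\to0$. We will often use the following fact: if a bounded sequence $R_n$ tends to zero strongly, then $R_nX\to0$ in Hilbert--Schmidt or trace norm whenever $X$ belongs to the corresponding class.

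\begin{lemma}\label{lem:rankone}
We have $H_n(z)\simeq J_nH(z)J_n^*$.
\end{lemma}

\begin{proof}
Let $e_n$ and $f_0$ be unit vectors spanning the ranges of $P_n^{(1)}-P_n^{(2)}$ and $\Pi^{(1)}-\Pi^{(2)}$. By Proposition \ref{prop:edge}, the phase of $e_n$ can be chosen so that
\begin{equation}\label{eq:en}
e_n-J_nf_0\to0 .
\end{equation}
Multiplication by $z$ maps the range of $P_n^{(2)}$ into that of $P_n$, and it maps $\cO_2$ into $\cO_1$. Hence
\[
H_n(z)=\langle\,\cdot\,,e_n\rangle(1-P_n)ze_n,\qquad H(z)=\langle\,\cdot\,,f_0\rangle(1-\Pi)zf_0 .
\]
By \eqref{eq:en}, \eqref{eq:mult} and Proposition \ref{prop:edge}, we have $(1-P_n)ze_n-J_n(1-\Pi)zf_0\to0$.
\end{proof}

\subsection{Second step. The bulk}

The commutator $C_n(z)$ has kernel $(z-w)K_n(z,w)$. We remove its edge part and put
\[
B_n=C_n(z)-J_nC(z)J_n^* .
\]
We also write $B_n(z,w)$ for the kernel of $B_n$, and $|S|=\int_SdA$. For $R>1$, let
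\[
\Lambda_{n,R}=\bigl\{(z,w):\dist(z,\Omega)\geq1/R,\ |z-w|\leq R/\sqrt n\bigr\}.
\]

\begin{proposition}\label{prop:bulk}
We have $\|B_n\|_2^2\to|S|$, and
\begin{equation}\label{eq:conc}
\lim_{R\to\infty}\limsup_{n\to\infty}\iint_{\C^2\setminus\Lambda_{n,R}}|B_n(z,w)|^2\,dA(z)\,dA(w)=0 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $\|B_n\|\to0$;
\item[(ii)] for bounded continuous $u$, we have $uB_n\simeq B_nu$ and $\Tr(uB_nB_n^*)\to\int_Su\,dA$;
\item[(iii)] $B_nP_n\simeq0$ and $B_n^*P_n\simeq B_n^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first count the mass. Since $P_n$ has finite rank,
\[
\|H_n(\bar z)\|_2^2=\int|z|^2K_n(z,z)\,dA-\|T_n(z)\|_2^2=\|H_n(z)\|_2^2 .
\]
On the boundary, by contrast, \eqref{eq:HH} gives
\[
\|H(\bar z)\|_2^2-\|H(z)\|_2^2=\frac1{2\pi i}\oint_\Gamma\bar z\,dz=-|S| .
\]
From \eqref{eq:alg} and Lemma \ref{lem:rankone} we conclude that
\begin{equation}\label{eq:count}
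\|C_n(z)\|_2^2=2\|H_n(z)\|_2^2\to2\|H(z)\|_2^2=\|C(z)\|_2^2+|S| .
\end{equation}
By \eqref{eq:mult} and Proposition \ref{prop:edge}, $B_nJ_n\to0$ strongly. So $J_n^*B_nJ_n$ tends to zero weakly in the Hilbert--Schmidt class, and $B_n$ is asymptotically orthogonal to $J_nC(z)J_n^*$. Now \eqref{eq:count} gives $\|B_n\|_2^2\to|S|$.

Next we locate this mass. Let $L_{n,R}$ be the operator with kernel $(z-w)K_n(z,w)1_{\Lambda_{n,R}}$. By \eqref{eq:mult}, the kernel of $J_nC(z)J_n^*$ tends to zero in $L^2(\Lambda_{n,R})$. Hence the kernel $B_n1_{\Lambda_{n,R}}$ differs from that of $L_{n,R}$ by $o(1)$ in $L^2$. By \eqref{eq:K2} and dominated convergence,
\begin{equation}\label{eq:marg}
\Tr(uL_{n,R}L_{n,R}^*)\to\int_{\dist(z,\Omega)\geq1/R}u(z)\int_0^{R^2\Delta Q(z)}xe^{-x}\,dx\;dA(z).
\end{equation}
For $u=1$ the right side tends to $|S|$ as $R\to\infty$. This is all of the mass of $B_n$, which proves \eqref{eq:conc}. It also shows that $\lim_R\limsup_n\|B_n-L_{n,R}\|_2=0$.

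The kernel of $L_{n,R}$ is bounded by $CR\sqrt n$, and the sections of its support have measure at most $R^2/n$. Schur's test gives $\|L_{n,R}\|\leq CR^3/\sqrt n$, and (i) follows. Part (ii) follows from \eqref{eq:conc} and \eqref{eq:marg}.

Finally, by Proposition \ref{prop:edge}, both $B_nP_n$ and $(1-P_n)B_n$ are $\simeq H_n(z)-J_nH(z)J_n^*$. So (iii) follows from Lemma \ref{lem:rankone}.
\end{proof}

\subsection{Final step. General Hankel operators}

\begin{proposition}\label{prop:hankel}
Let $\phi$ and $\psi$ be $C^1$ matrix functions on $\C$ that are constant outside a compact set. Then $\|H_n(\phi)\|_2\leq C\|\nabla\phi\|_\infty$, and
\begin{equation}\label{eq:hankel}
H_n(\phi)\simeq J_nH(\phi)J_n^*-(\dbar\phi)B_n^* .
\end{equation}
Consequently,
\begin{equation}\label{eq:product}
\bigl\|H_n(\phi^*)^*H_n(\psi)-J_nH(\phi^*)^*H(\psi)J_n^*-B_n(\partial\phi)(\dbar\psi)B_n^*\bigr\|_1\to0 .
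\end{equation}
\end{proposition}

\begin{proof}
For the first two assertions we may take $\phi$ scalar. The kernel of $C_n(\phi)$ is the kernel of $C_n(z)$ multiplied by
\[
d_\phi(z,w)=\frac{\phi(z)-\phi(w)}{z-w},\qquad|d_\phi|\leq\|\nabla\phi\|_\infty .
\]
Together with \eqref{eq:count}, this gives the bound. We denote multiplication of kernels by $\circ$.

On the boundary we also have $C(\phi)=d_\phi\circ C(z)$, because $[z,[\phi,\Pi]]=[\phi,[z,\Pi]]$. The function $d_\phi$ is bounded, and it is continuous off the diagonal, which is a null set in $\Gamma\times\Gamma$. Dominated convergence on $\Gamma\times\Gamma$ therefore gives
\[
d_\phi\circ\bigl(J_nC(z)J_n^*\bigr)\simeq J_nC(\phi)J_n^*,
\qquad\text{so that}\qquad
C_n(\phi)\simeq J_nC(\phi)J_n^*+d_\phi\circ B_n .
\]
The same argument applies to $\phi=\bar z$. Since $C_n(\bar z)=-C_n(z)^*$ and $C(\bar z)=-C(z)^*$, it yields $d_{\bar z}\circ B_n\simeq-B_n^*$.

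Uniformly on $\Lambda_{n,R}$ we have $d_\phi(z,w)=\partial\phi(z)+\dbar\phi(z)\,d_{\bar z}(z,w)+o(1)$. By \eqref{eq:conc},
\[
C_n(\phi)\simeq J_nC(\phi)J_n^*+(\partial\phi)B_n-(\dbar\phi)B_n^* .
\]
We multiply by $P_n$ on the right and use Propositions \ref{prop:edge} and \ref{prop:bulk}(iii). This gives \eqref{eq:hankel}.

To get \eqref{eq:product}, multiply two instances of \eqref{eq:hankel} and note that $(\dbar(\phi^*))^*=\partial\phi$. Each cross term contains a fixed Hilbert--Schmidt factor and a factor $B_n$ or $B_n^*$. We approximate the fixed factor by one of finite rank. Since $\|B_n\|_2$ is bounded and $\|B_n\|\to0$, the cross terms tend to zero in trace norm.
\end{proof}

\section{Proof of Theorem \ref{th:general}}

By Proposition \ref{prop:boundary}(iii), it suffices to prove that
\[
e^{-m_n(\ell)}\frac{Z_n(g)}{Z_n(I_r)}\to e^{\mathcal I_S}E(\theta)
\]
along any subsequence for which $\theta_n\to\theta$.

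We extend $a_s$ from $S$ to $\C$ by a bounded linear extension operator, with values in the $C^1$ functions supported in a fixed disc. We then extend $g_s$ by solving $\dot g_s=g_sa_s$. Let $U_{n,s}$ and $F_n$ be as in \eqref{eq:F}, with $P=P_n$. By Proposition \ref{prop:hankel}, $\|F_n-1\|_1$ is bounded. By Lemma \ref{lem:out}, we have $\|T_n(g-g_1)\|_1\to0$ and
\[
\det U_{n,1}=\exp\int_0^1\Tr T_n(a_s)\,ds=e^{m_n(\ell)+o(1)} .
\]
The Fredholm determinant is uniformly continuous on sets that are bounded in trace norm. Hence \eqref{eq:slater} gives
\[
e^{-m_n(\ell)}\frac{Z_n(g)}{Z_n(I_r)}=\det F_n+o(1).
\]

We need to know how $U_{n,s}^{-1}$ acts on the edge part and on the bulk part. Let $a$ be a bounded continuous matrix function. By \eqref{eq:mult} and Proposition \ref{prop:edge}, $T_n(a)J_n-J_nT(a)\to0$ strongly. By Proposition \ref{prop:bulk}(ii) and (iii), $B_n^*T_n(a)\simeq aB_n^*$. Both relations pass to finite products.

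Now $U_{n,s}^{-1}$, $U_s^{-1}$ and $g_s^{-1}$ are given by one and the same series of iterated integrals, in $T_n(a_\cdot)$, $T(a_\cdot)$ and $a_\cdot$ respectively. Its $k$th term has norm at most $C^k/k!$, uniformly in $n$. By dominated convergence, for each $s$,
\begin{equation}\label{eq:U}
(U_{n,s}^{-1})^*J_n-J_n(U_s^{-1})^*\to0\ \text{ strongly},\qquad
B_n^*U_{n,s}^{-1}\simeq g_s^{-1}B_n^* .
\end{equation}

We insert \eqref{eq:product} and \eqref{eq:U} in \eqref{eq:F}. The integrand is bounded in trace norm, uniformly in $n$ and $s$. So, with an error that tends to zero in trace norm,
\[
F_n=1+J_n(F-1)J_n^*+Y_n+o(1),\qquad
Y_n=B_n\left(\int_0^1(\partial g_s)(\dbar a_s)\,g_s^{-1}\,ds\right)B_n^* .
\]
By Proposition \ref{prop:bulk}, $\|Y_n\|_1$ is bounded, $\|Y_n\|\to0$ and $\Tr Y_n\to\mathcal I_S$. These properties give $\det(1+Y_n)\to e^{\mathcal I_S}$. They also give $\|J_n(F-1)J_n^*Y_n\|_1\to0$. Since $J_n$ is an isometry,
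\[
\det F_n=\det\bigl(1+J_n(F-1)J_n^*\bigr)\det(1+Y_n)+o(1)=E(\theta)\,e^{\mathcal I_S}+o(1).
\]
This proves the theorem.\qed

\section{Proof of Theorem \ref{th:WZW}}

Here $m=0$, so $E$ is a constant and the limit in \eqref{eq:mainWZW} equals $e^{\mathcal I_S}E$. We are free to choose the path. Indeed, a different choice changes $\ell$ near $S$ by a constant in $2\pi i\mathbb Z$, and hence changes $m_n(\ell)$ by an element of $2\pi i\mathbb Z$ plus $o(1)$.

By \eqref{eq:F}, $E\neq0$ if and only if $T(g)$ is invertible on the range of $\Pi$. By Proposition \ref{prop:fact}, the limit is therefore zero when there is no canonical factorization. From now on we assume that there is one.

\subsection{Choice of the path}

We construct a path from $I_r$ to $g^S$, as in Proposition \ref{prop:action}(i), such that
\begin{equation}\label{eq:pathfact}
g_s=g_{-,s}\,g_{+,s}\quad\text{on }\overline\Omega,
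\end{equation}
with $g_{+,s}$ and $g_{-,s}^*$ holomorphic and invertible.

Each component of $\Omega$ is conformally a disc. Dilations of the disc deform $g_\pm$ to constants, and $GL_r(\C)$ is connected. This gives a path $k_s$ on $\overline\Omega$ of the form \eqref{eq:pathfact}, with $k_1=g^S$ there. We extend $k_s$ to $S$ by extending $k_s^{-1}\dot k_s$.

The map $u=k_1^{-1}g^S$ equals $I_r$ on $\overline\Omega$. If each component of $\overline\Omega$ is collapsed to a separate point, the resulting space is again a sphere. Since $\pi_2(GL_r(\C))=0$, there is a homotopy $u_s$ from $I_r$ to $u$ through maps that are constant on each component of $\overline\Omega$. By approximation we may take it smooth on $[0,1]\times S$. The path $g_s=k_su_s$ has the required properties.

\subsection{Calculation of $E$}

We show that $E=e^{\mathcal I_\Omega}$ for this path. This is a form of the classical relation between Toeplitz determinants and the Wess--Zumino term, compare \cite{Mic}.

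We work on the range of $\Pi$ and drop the subscript $s$ from the factors. If $\phi$ is holomorphic in $\Omega$ and continuous on $\overline\Omega$, then $H(\phi)=0$. By \eqref{eq:alg}, it follows that $T(g_s)^{-1}=T(g_+^{-1})T(g_-^{-1})$. Put
\[
b=g_-^{-1}\dot g_-,\qquad\psi=bg_++\dot g_+,
\]
so that $\dot g_s=g_-\psi$ and $a_s=g_+^{-1}\psi$. Then
\begin{align*}
\frac d{ds}\log\det\bigl(T(g_s)U_s^{-1}\bigr)
&=\Tr\bigl(T(g_s)^{-1}T(\dot g_s)-T(a_s)\bigr)\\
&=\Tr\bigl(T(g_+^{-1})T(\psi)-T(g_+^{-1}\psi)\bigr)
=-\Tr\Bigl(H\bigl((g_+^{-1})^*\bigr)^*H(\psi)\Bigr).
\end{align*}
For holomorphic scalar $\phi$, formula \eqref{eq:HH} and Stokes' theorem give
\[
\Tr\bigl(H(\bar\phi)^*H(\psi)\bigr)=\int_\Omega\partial\phi\,\dbar\psi\,dA .
\]
Applying this to each entry, we find that the derivative above equals
\[
\int_\Omega\tr\bigl(g_+^{-1}(\partial g_+)\;g_+^{-1}(\dbar b)g_+\bigr)\,dA .
\]
On $\Omega$ we have $g_s^{-1}\partial g_s=g_+^{-1}\partial g_+$ and $\dbar a_s=g_+^{-1}(\dbar b)g_+$. So this is the inner integral in \eqref{eq:I}, and integration in $s$ gives $E=e^{\mathcal I_\Omega}$. Proposition \ref{prop:action}(i) now yields \eqref{eq:mainWZW}.

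If $g=M$ is positive definite, then $M^S=e^\Phi$. We compute $\mathcal W(M^S)$ along the path $e^{s\Phi}$ by Proposition \ref{prop:action}(ii). Both sides of \eqref{eq:mainWZW} are positive, and taking logarithms gives \eqref{eq:mainpos}.\qed

\section{Proof of Theorem \ref{th:OP}}

Operators act on matrix functions column by column. Put $A_n=T_n(M)+1-P_n$ and $A=T(M)+1-\Pi$. These operators have uniformly bounded inverses, and $A_nJ_n-J_nA\to0$ strongly. Hence $A_n^{-1}J_n-J_nA^{-1}\to0$ strongly.

The vector $f_0$ represents, up to a constant, the functional $f\mapsto\lim_{z\to\infty}zf(z)$ on $\cO_1$. So $T(\bar\phi)f_0=\overline{\phi(\infty)}f_0$ for holomorphic $\phi$. Since $T(M)^{-1}=T(D^{-1})T((D^*)^{-1})$, relation \eqref{eq:en} gives
\begin{equation}\label{eq:op1}
A_n^{-1}(e_nI_r)=J_n\bigl(f_0\,D^{-1}(D(\infty)^*)^{-1}\bigr)+o(1)\quad\text{in }L^2 .
\end{equation}
On the other hand, write $e_n=c_np_ne^{-nQ/2}$ and $N_n=\mathcal H_n^M/\mathcal H_n$. By orthogonality,
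\begin{equation}\label{eq:op2}
A_n^{-1}(e_nI_r)=c_n\,p_n^MN_n^{-1}e^{-nQ/2}.
\end{equation}
We take the inner product of \eqref{eq:op1} and \eqref{eq:op2} with $e_n$, and obtain $N_n^{-1}\to D(\infty)^{-1}(D(\infty)^*)^{-1}$. This is the first assertion.

Let $z$ lie in a compact subset of $\C\setminus S$, and take $\delta'$ so small that this subset misses $\{|t|\leq\delta'\}$. We repeat the derivation of \eqref{eq:coarea} with $q(\zeta)=1/(\zeta-z)$ and $\deg p<n$. Each contour integral now equals $2\pi i\,p(z)/G_n(z)$. Therefore
\[
n^{-1/4}\frac{p(z)}{G_n(z)}=\gamma_n'\,\bigl\langle pe^{-nQ/2},\phi_n\varepsilon_n\bigr\rangle,
\]
where the constants $\gamma_n'$ do not depend on $p$ or $z$ and have a nonzero limit. Suppose that $pe^{-nQ/2}=J_nf+o(1)$ with $f$ in the range of $\Pi$. By \eqref{eq:mult} and Cauchy's formula, the right side then tends to a fixed nonzero multiple of $f(z)$, uniformly in $z$.

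We apply this to \eqref{eq:en} and to \eqref{eq:op1}--\eqref{eq:op2}, and divide. The division is allowed in the unbounded component of $\C\setminus S$. Indeed, the unitary map in the proof of Proposition \ref{prop:fact} sends $f_0$ to a nonzero constant, so $f_0$ has no finite zeros there. We obtain
\[
\frac{p_n^M(z)N_n^{-1}}{p_n(z)}\to D(z)^{-1}(D(\infty)^*)^{-1},
\]
and the second assertion follows from the first.\qed

\section{Conclusions and outlook}

We have proved a Szeg\H{o}--Widom theorem for planar weights and regular droplets of any topology. The constant term is the product of a local bulk functional and a Fredholm determinant on the edge. Each factor depends on a choice of path. For a connected droplet their product is the exponential of a WZW action on the sphere, and the non-quadratic part of this action accounts for the failure of the central limit theorem in Corollary \ref{cor:law}.

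For disconnected droplets we have left $E(\theta)$ in the form of an operator determinant. We expect that it can be expressed through non-abelian theta functions on the doubles of the components of $\Omega$, but we have not proved this. Our argument gives no rate of convergence. It also does not cover singular boundary points of the droplet, or symbols with zeros or jumps on $S$.

\end{document}
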